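\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\HH}{\mathbb H}
\newcommand{\Ga}{\Gamma}\newcommand{\Lam}{\Lambda}
\newcommand{\mf}{\mathfrak}\newcommand{\ca}{\mathcal}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}\newcommand{\bs}{\backslash}
\newcommand{\ee}{\mathbf e}\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\oO}{O}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Mat}{Mat}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Diff}{Diff}
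\DeclareMathOperator{\eu}{eu}

\begin{document}

\title{Flat cycles span the first unstable homology of arithmetic orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lam$ be a unimodular lattice of signature $(p,q)\neq(3,3)$ with $1\le p\le q$ and $p+q\ge3$. For every finite-index subgroup of $\SO(\Lam)$, we show that a cohomology class of degree $p$ vanishes on all compact maximal flats only if it is stable. For $p\ge2$ and $q\ge5$, the span of these flats at level $N$ has dimension of exact order $N^{p+q}$. We give an application to characteristic classes of manifold bundles.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lam$ be a unimodular lattice of signature $(p,q)$, where $1\le p\le q$ and $n:=p+q\ge3$. Write $G$ for the identity component of $\SO(p,q)$ and $X=G/K$ for its symmetric space. A finite-index subgroup $\Ga<\SO(\Lam)$ contains copies of $\Z^p$ acting cocompactly by translations on maximal flats of $X$. Their fundamental classes in $H_p(\Ga;\Q)$ are the \emph{flat cycles}.

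Tshishiku \cite[Thm.~1]{Tsh} proved that $\dim H^p(\Ga;\Q)$ is unbounded as $\Ga$ varies, by finding subgroups with many independent flat cycles. Our main result determines the span of the flat cycles for every $\Ga$. Call a cohomology class \emph{stable} if it is represented by a $G$-invariant form on $X$.

\begin{thm}\label{thm:span}
Assume $(p,q)\ne(3,3)$, and let $\Ga<\SO(\Lam)$ be any finite-index subgroup. A class in $H^p(\Ga;\C)$ vanishes on every flat cycle if and only if it is stable. In particular, if $p$ is odd, then the flat cycles span $H_p(\Ga;\Q)$.
\end{thm}

Next we measure this span. Let $\Ga(N)$ be the kernel of $\SO(\Lam)\cap G\to\GL(\Lam/N\Lam)$.

\begin{thm}\label{thm:growth}
Assume $p\ge2$ and $p+q\ge7$. For every $N\ge3$, the flat cycles span a subspace of $H_p(\Ga(N);\Q)$ of dimension at least $N^{p+q}/350$. If moreover $(p,q)\ne(4,4)$, then
\[\dim H_p(\Ga(N);\Q)\le C N^{p+q}\]
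for a constant $C$ depending only on $\Lam$.
\end{thm}

At level one there is an exact formula in terms of cusp forms.

\begin{thm}\label{thm:one}
Assume that $\Lam$ is even, $p\ge2$, and $q\ge5$. The flat cycles span a subspace of $H_p(\Ga(1);\Q)$ of dimension $\dim S_{n/2}(\SL_2(\Z))$ if $p<q$, and of twice this dimension if $p=q$.
\end{thm}

For the application, let $W_g=\#_g(S^d\times S^d)$ with $d$ even, and take $\Lam=H_d(W_g)$. Let $\Diff^\Ga(W_g)$ be the group of orientation-preserving diffeomorphisms that act on $\Lam$ through $\Ga$.

\begin{cor}\label{cor:diff}
If $g\ge4$, $2d\ge g+4$, and $N\ge3$, then $\dim H^g(B\Diff^{\Ga(N)}(W_g);\Q)\ge N^{2g}/350$.
\end{cor}

We now compare these statements with earlier work.

The degree $p$ is the first interesting one: when $G$ is simple, all classes of lower degree are stable by Li--Sun \cite{LS}.

Flat cycles were studied for $\SL_m(\Z)$ by Avramidi--Nguyen-Phan, who asked how fast their span grows in congruence covers \cite[\S9]{ANP}. For orthogonal groups, the best previous bound we know is due to Studenmund--Tshishiku \cite{ST}. They take $\Lam$ even, $p=q$ even, and $N$ a large power of a suitable prime, and they obtain the lower bound $\mathrm{vol}^{(p-1-\epsilon)/p^2}$. In such a tower with $p\ge4$, Theorem \ref{thm:growth} gives $\mathrm{vol}^{2/(2p-1)}$, and it shows that this is optimal for $p\ge5$.

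The exponent $p+q$ has appeared before for theta lifts. Quantifying work of J.-S.\ Li \cite{Li}, Cossutta--Marshall \cite{CM} count the theta lifts in $L^2$-cohomology at levels $c\ell^j$, for a fixed good prime $\ell$. They obtain $O(\ell^{jn})$, with a matching lower bound when $n$ is even and $c$ is suitably divisible. Injectivity of the Kudla--Millson lift \cite{BF,MZ} gives lower bounds on ordinary cohomology when $q$ is large compared to $p$. In that range, the Betti number implicit in Theorem \ref{thm:one} can be read off from \cite{BF} and the theorem of Bergeron--Li--Millson--Moeglin \cite{BLMM}. These papers do not concern flat cycles. Branchereau \cite{Br} computes the theta series of the cycles of a maximal torus, and relates their span in homology to a span of modular forms, without determining either.

Two limitations should be stated. We do not know whether Theorem \ref{thm:span} holds in signature $(3,3)$. Also, \cite{BLMM} rests on Arthur's endoscopic classification. We use \cite{BLMM} only for the upper bounds in Theorems \ref{thm:growth} and \ref{thm:one}, and for Theorem \ref{thm:span} when $p=q$ is odd.

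\vspace{.1in}
{\bf About the proof of Theorem \ref{thm:span}.} Closed geodesics span the first homology of a hyperbolic surface. So a class that vanishes on flat cycles vanishes on $H_1\otimes\dots\otimes H_1$ of every totally geodesic product of $p$ surfaces. When compact products of this kind exist, we deduce that the class is stable by the restriction method of Burger--Sarnak \cite{BS} and Harris--Li \cite{HL}. The local input is the positivity of one integral over a hyperboloid.

When $p=q$ is odd there are no such products, and we use two modular curves times a fixed flat torus. We write the class as a Kudla--Millson lift and show that its periods on these cycles determine its Fourier--Jacobi coefficient. This second argument also gives the lower bounds.

\vspace{.1in}
{\bf Section outline.} In \S\ref{sec:harm} we describe the harmonic forms of degree $p$. The two arguments for Theorem \ref{thm:span} occupy \S\ref{sec:surf} and \S\ref{sec:theta}. The remaining results are proved in \S\ref{sec:count}.

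\section{Cohomology of arithmetic groups: harmonic forms}\label{sec:harm}

\subsection{Setup.} Set $V=\Lam\otimes\Q$. By the classification of indefinite unimodular lattices, $V\cong\lan1\ran^p\oplus\lan-1\ran^q$. Let $\ca H$ be the direct limit of $H^p(\Ga;\C)$ over the finite-index subgroups $\Ga$. Each $H^p(\Ga;\C)$ injects into $\ca H$, and the rational orthogonal group $\oO(V)$ acts on $\ca H$.

Call a class \emph{null} if it vanishes on all flat cycles. This property does not depend on $\Ga$ and is preserved by $\oO(V)$. Stable classes are null, because a Weyl reflection in $G$ reverses the orientation of a given maximal flat. We must prove the converse. The last sentence of Theorem \ref{thm:span} then follows, since the compact dual of $X$ has no odd rational cohomology below degree $n-1$.

If $p=1$, then every element of $\Ga$ is a product of two loxodromic elements, so closed geodesics span $H_1$. If $(p,q)=(2,2)$, then $\Ga$ is virtually a product of two free Fuchsian groups, so products of closed geodesics span $H_2$. \emph{From now on we assume $p\ge2$ and $(p,q)\ne(2,2),(3,3)$.}

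The group $\tG=\Spin(V)$ has strong approximation and trivial congruence kernel \cite{Ra,PR}. Hence $\ca H$ is computed by functions on $\tG(\Q)\bs\tG(\A)$. A \emph{congruence subgroup of $\SO(\Lam)$} is one containing the kernel of reduction modulo some integer, which is a stronger condition than having finite index. The spinor norm is trivial on such a subgroup \cite[\S4]{MR}, so each $\Ga(N)$ is one.

\subsection{Square-integrable representatives.}

\begin{prop}\label{prop:L2}
Every class in $\ca H$ is represented by a unique square-integrable harmonic automorphic form.
\end{prop}

\begin{proof}
We follow the method of \cite{LS}. By Franke \cite[Thms.~14, 18]{Fr}, $\ca H=H^p(\mf g,K;\ca A)$, where $\ca A$ is the space of automorphic forms with trivial generalized infinitesimal character. Moreover, the quotient of $\ca A$ by its square-integrable part has a finite filtration whose graded pieces are sums of direct summands of modules
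\[\Ind_P^{\tG}\big(\Pi\otimes e^\lambda\otimes\Sym\mf a_P^*\big).\]
Here $P$ is a proper rational parabolic, $\Pi$ is unitary, and $\lambda$ is real and dominant. It suffices to show that these modules have no cohomology in degrees $\le p$.

Suppose one does, and let $\mf n$ be the nilradical of $P$. By \cite[III.3.3]{BW}, there is a Kostant representative $w$ with $w\rho|_{\mf a_P}=-\lambda$ such that $\Pi\otimes F_w$ has cohomology in some degree $j$ with $\ell(w)+j\le p$. Here $F_w\subset H^{\ell(w)}(\mf n)$ has highest weight $w\rho-\rho$.

Use a fundamental Cartan subalgebra of the Levi factor, with a positive system stable under the Cartan involution. Since $\Pi$ is unitary, complex conjugation negates the component of $w\rho$ orthogonal to $\mf a_P$ \cite[II.6.12]{BW}. So $\lan w\rho,\beta+\bar\beta\ran=-2\lan\lambda,\beta\ran\le0$ for each root $\beta$ of $\mf n$. As $\ell(w)$ counts the roots of $\mf n$ with $\lan w\rho,\beta\ran<0$, we get $\ell(w)\ge\frac12\dim\mf n$. Thus $\dim\mf n\le2p$.

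For the stabilizer of an isotropic $r$-plane, $\dim\mf n=r(n-2r)+\binom r2$. This is concave in $r$. It exceeds $2p$ at $r=2$ if $q\ge4$, and at $r=p$ unless $(p,q)$ is $(2,3)$, $(3,4)$, $(4,4)$, or $(5,5)$. Inspecting these four signatures leaves three possibilities:
\begin{enumerate}
\item[(i)] $P$ is the stabilizer of an isotropic line;
\item[(ii)] $q\le p+1$ and $P$ is the stabilizer of an isotropic $p$-plane;
\item[(iii)] $(p,q)=(2,3)$ and $P$ is a Borel subgroup.
\end{enumerate}
In case (iii), $-w\rho$ is dominant, so $\ell(w)=4>p$.

In cases (i) and (ii) we have $\dim\mf n>p$ and $\ell(w)\ge2$. The derived Levi algebra is $\mf{so}(p-1,q-1)$ or $\mf{sl}_p(\R)$, which is simple of real rank $p-1$. If $\dim F_w>1$, then $j\ge p-1$ by the vanishing theorem \cite[V.3.4]{BW}, so $\ell(w)+j>p$. Finally, $\dim F_w=1$ forces $\ell(w)\in\{0,\dim\mf n\}$, which is again impossible. In case (i) this holds because $H^*(\mf n)$ is the exterior algebra of the standard representation. In case (ii) it holds because $w\rho$ is then a string $(a,a-1,\dots,a-p+1)$ with distinct absolute values, so its entries are all $\ge0$ or all $\le0$.
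\end{proof}

\subsection{Types of harmonic forms.} Write $V_\R=V_+\oplus V_-$, with orthonormal coordinates $x_1,\dots,x_p$ and $y_1,\dots,y_q$. Then $\mf p=V_+\otimes V_-$, and the diagonal matrices form a maximal abelian subspace $\mf a\subset\mf p$. A $p$-form $\omega$ on $\Ga\bs X$ is a $K$-map from $\bigwedge^p\mf p$ to functions on $\Ga\bs G$. Let $\phi_\omega$ be its value on a fixed generator of $\bigwedge^p\mf a$.

A square-integrable harmonic form decomposes according to the irreducible representations of $G$ that it generates. We call these its \emph{types}.

\begin{lem}\label{lem:types}
Assume $q\ge4$. The nontrivial types in degree $p$ are as follows.
\begin{enumerate}
\item[(a)] A representation $\pi^-$, whose forms factor through the $K$-type $\det V_+\otimes\Sym^p_0V_-$. Here $\Sym_0$ denotes harmonic polynomials.
\item[(b)] If $p=q$, the representation $\pi^+$ obtained by exchanging $V_+$ and $V_-$.
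\item[(c)] If $(p,q)=(2,4)$, types whose forms are holomorphic or antiholomorphic.
\item[(d)] If $(p,q)=(4,4)$, the twists of $\pi^-$ by automorphisms of $(\mf g,\mf k)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Vogan--Zuckerman \cite{VZ}, each type is a module $A_{\mf q}$ attached to some $\xi\in i\mf k$. Its cohomology starts in degree $R$, the number of positive eigenvalues of $\xi$ on $\mf p$. In that degree it is one-dimensional and is carried by a $K$-type of multiplicity one, which determines the module.

Suppose $\xi$ has $a$ positive eigenvalues on $V_+$ and $b$ on $V_-$. Its kernel on $\mf p$ has dimension at most $(p-2a)(q-2b)+2ab$, so $R\ge pb+qa-3ab$. If $ab=0$, then $0<R\le p$ gives (a) or (b). Otherwise, evaluating at the corners of $[1,p/2]\times[1,q/2]$ gives $R\ge\min(n-3,pq/4)$, which exceeds $p$ for $q\ge5$.

For $q=4$ the only further solutions have $p\in\{2,4\}$ and all eigenvalues of $\xi$ on $V$ of the same absolute value. For $p=2$ this is (c). For $p=4$ we have $\mf k=\mf{su}(2)^4$, with coroots $h_1,\dots,h_4$, and all solutions are conjugate to multiples of some $h_i+h_j$ with $i\ne j$. By triality, automorphisms of $\mf g$ permute the four factors arbitrarily. This gives (d).
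\end{proof}

We use a classical model of $\pi^-$ as a discrete series of a hyperboloid, cf.\ \cite{FJ}. Let $\ca Y=\{|y|^2-|x|^2=1\}$ and
\begin{equation}\label{eqn:f}
f=y_1\cdots y_p\,|y|^{2-q-2p}.
\end{equation}
This function is harmonic in $y$, independent of $x$, and homogeneous of degree $2-n$. So its restriction to $\ca Y$ is killed by the Casimir operator. It lies in $L^2(\ca Y)$, because the volume element grows like $r^{n-3}dr$. These two facts also hold in signatures $(1,2)$ and $(2,2)$.

Now let $q\ge4$. Every constituent of the unitary representation generated by $f$ has Casimir eigenvalue zero and contains the $K$-type in Lemma \ref{lem:types}(a). Hence this representation is $\pi^-$. The projection $\bigwedge^p\mf p\to\det V_+\otimes\Sym^pV_-$ sends $\bigwedge^p\mf a$ to the line through $y_1\cdots y_p$. Therefore, \emph{if $\omega\ne0$ has type $\pi^-$, then $\phi_\omega$ corresponds to a nonzero multiple of $f$.}

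The next lemma is a variant of the low-rank arguments of Howe and Piatetski-Shapiro, cf.\ \cite{PS}.

\begin{lem}\label{lem:cong}
Assume $p\ge3$. Every harmonic form of type $\pi^\pm$ is invariant under a congruence subgroup of $\SO(\Lam)$.
\end{lem}

\begin{proof}
View a component of the form as an automorphic form $\phi$ on $\tG(\A)$. It suffices to show that $\phi$ is fixed by $\mu_2(\A_f)$, where $\mu_2$ is the kernel of $\tG\to\SO(V)$.

Write $X_{ab}\in\mf g$ for $a\wedge b$. For pairwise orthogonal $e,a,b,c\in V$, the Pl\"ucker element
\[X_{bc}X_{ea}-X_{ac}X_{eb}+X_{ab}X_{ec}\]
kills every smooth function on $V_\R$ or $\ca Y$. So it and all its conjugates annihilate $\pi^\pm$. It therefore kills $\phi$ and its Fourier coefficients when it acts by differentiation on the left.

Take $e$ isotropic, and let $V_0$ be the complement of a hyperbolic plane containing $e$. Expand $\phi=\sum_{v\in V_0}\phi_v$ along the abelian group $\{\exp X_{ea}:a\in V_0\}$, so that $X_{ea}\phi_v=2\pi i(a\cdot v)\phi_v$. Fix $v\ne0$. Since $p\ge3$ and $q\ge4$, there is a rational subspace $B\subset V_0\cap v^\perp$ of signature $(1,2)$. Choose $a\in V_0\cap B^\perp$ with $a\cdot v\ne0$. The Pl\"ucker element gives $X_{bc}\phi_v=0$ for orthogonal $b,c\in B$.

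Thus $\phi_v$ is left invariant under both the real and the rational points of $\Spin(B)$. By strong approximation it is invariant under the adelic points, which contain $\mu_2(\A_f)$. So for $\epsilon\in\mu_2(\A_f)$, the function $\epsilon\phi-\phi$ equals its constant term. It is then invariant under the adelic unipotent group above and all its rational conjugates. Hence it is constant, and so it is zero.
\end{proof}

\section{Flat cycles in products of surfaces}\label{sec:surf}

In this section we prove Theorem \ref{thm:span} when $q\ge4$ and either $p$ is even or $p<q$.

\subsection{Choosing a subgroup.} Let $m=\max(2,\lceil p/2\rceil)$. Choose distinct primes $r_1,\dots,r_{m-1}$ congruent to $3$ modulo $4$, and let $r_m$ be their product. The forms $\lan1,1,-r_i,-r_i\ran$ are anisotropic. Their sum is $\lan1\ran^{2m}\oplus\lan-1\ran^{2m}$, by the classification of Hermitian forms over $\Q(i)$. Cancelling $2m-p$ copies of $\lan1\ran$ from the last form, we obtain an orthogonal decomposition
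\[V=V_1\oplus\dots\oplus V_s\oplus V'.\]
Here $V'$ is negative definite, and each $V_i$ is $\lan1,1,-r_i,-r_i\ran$ or $\lan1,-r_i,-r_i\ran$.

The group $\prod\Spin(V_i)$ is a product of $p$ norm-one groups of indefinite quaternion division algebras. Its real points are $H\cong\SL_2(\R)^p$, and products of its congruence subgroups give products of $p$ closed surfaces. Choose the coordinates on $V_\R$ compatibly with the decomposition, so that $\mf a\subset\mf h$. Let $\Delta$ be the Casimir operator of $H$, normalized as the nonnegative Laplacian of $\HH^p$, where $\HH$ is the hyperbolic plane. It is a self-adjoint operator in every unitary representation of $H$.

Let $\omega$ be the harmonic representative of a class $\alpha\in\ca H$. The next two propositions together show that $\alpha$ is stable if it is null.

\subsection{Restricting to surfaces.}

\begin{prop}\label{prop:BS}
If $\alpha$ is null, then $\phi_\omega$ is orthogonal to the kernel of $\Delta$ in $L^2(\Ga\bs G)$.
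\end{prop}

\begin{proof}
Write $\phi=\phi_\omega$, and take $\Ga$ to be the image of a congruence subgroup of $\tG$. All quotients are given volume one. For $\gamma\in\tG(\Q)$, the restriction of $\gamma^*\omega$ to $\HH^p$ descends to a product of closed congruence surfaces. Products of closed geodesics there are flat cycles. So the restricted class has no K\"unneth component in $H^1\otimes\dots\otimes H^1$.

Consider $\phi_\gamma(h)=\phi(\gamma h)$. It has weights $(\pm2,\dots,\pm2)$ under $\SO(2)^p$, and it encodes the part of the restricted form of multidegree $(1,\dots,1)$. On these weights $\Delta$ is the Hodge Laplacian, so $\phi_\gamma$ is orthogonal to $\ker\Delta$. The nonzero eigenvalues on $1$-forms of each surface are at least $3/16$, by Selberg \cite{Se} and Jacquet--Langlands \cite{JL}. Hence
\begin{equation}\label{eqn:heat}
\lan e^{-t\Delta}\phi_\gamma,\phi_\gamma\ran\le e^{-3t/16}\|\phi_\gamma\|^2\qquad(t>0).
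\end{equation}

Fix $h\in H$ and put $F(g)=\phi(gh)\overline{\phi(g)}$. This function and all its derivatives are integrable. By equidistribution of Hecke points \cite{BS}, there are Hecke averages $T_jF(g)$ of the values $F(\gamma g)$ that converge weakly to $\int F$. Their derivatives are bounded in $L^1$, so by the Sobolev and Arzel\`a--Ascoli theorems they converge locally uniformly. Integrate over the compact $H$-orbit of the identity. This exhibits $h\mapsto\lan h\phi,\phi\ran$ as a bounded pointwise limit of convex combinations of the functions $h\mapsto\lan h\phi_\gamma,\phi_\gamma\ran$.

On weights $(\pm2,\dots,\pm2)$, the operator $\Delta$ differs by a constant from a left-invariant Laplacian of $H$. So $e^{-t\Delta}$ acts on such vectors by integration against a fixed multiple of the heat kernel of $H$, which is integrable. By dominated convergence, \eqref{eqn:heat} holds for $\phi$. Now let $t\to\infty$.
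\end{proof}

\begin{prop}\label{prop:local}
If $\alpha$ is not stable, then $\phi_\omega$ is not orthogonal to the kernel of $\Delta$.
\end{prop}

\begin{proof}
The projection onto $\ker\Delta$ preserves each $G$-subrepresentation. So we may assume that $\omega\ne0$ has a single nontrivial type.

For type $\pi^-$ we may replace $\phi_\omega$ by $f\in L^2(\ca Y)$. Write $v=v_1+\dots+v_s+v'$. Let $f_i$ be the function \eqref{eqn:f} for the space $V_i$, defined on its negative vectors. The open subset of $\ca Y$ on which every $v_i$ is negative is fibered by products of hyperboloids, with parameters $v_i\cdot v_i$ and $v'$. Choose a nonzero compactly supported smooth function $\chi\ge0$ of these parameters, and put
\[f'(v)=\chi\cdot f_1(v_1)\cdots f_s(v_s).\]
Then $f'\in L^2(\ca Y)$, and $\Delta f'=0$ because $\chi$ is $H$-invariant. The product $ff'$ is $(y_1\cdots y_p)^2\chi$ times a positive function. So $\lan f,f'\ran>0$, as required. Type $\pi^+$ is symmetric, since every $V_i$ has signature $(2,2)$ when $p=q$.

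In case (c) of Lemma \ref{lem:types}, $\omega$ restricts to a holomorphic or antiholomorphic form on each translate of $\HH\times\HH$. Hence $\Delta\phi_\omega=0$. Also $\phi_\omega\ne0$, because the tangent planes of these translates span the second exterior power of the holomorphic tangent space $V_-\otimes\C$.

In case (d), apply an automorphism carrying the type to $\pi^-$. It carries $\mf h$ to a subalgebra generated by four orthogonal roots of a split Cartan subalgebra in $\mf p$. Such roots have the form $e_i\pm e_j$, $e_k\pm e_l$. So this subalgebra again comes from a splitting of $V_\R$ into two spaces of signature $(2,2)$, and the computation for $\pi^-$ applies.
\end{proof}

\section{Flat cycles and theta series}\label{sec:theta}

It remains to prove Theorem \ref{thm:span} for $p=q\ge5$ odd and for $(p,q)=(2,3)$. Since the tools are needed again in \S\ref{sec:count}, we keep only the standing assumptions of \S\ref{sec:harm}.

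\subsection{The Kudla--Millson lift.} Put $k=n/2$ and $\ee(z)=e^{2\pi iz}$. Let $Q(x)$ be a positive rational multiple of $-x\cdot x$, with bilinear form $(\,,)$. Let $\psi$ be the character of $\A_f$ with $\psi(z)=\ee(-z)$ for $z\in\Q$.

The metaplectic cover $\Mp$ of $\SL_2(\A_f)$ acts by the Weil representation on the space $\ca S(V)$ of locally constant, compactly supported functions on $V\otimes\A_f$. This action commutes with the orthogonal group. The group $\Mp$ also acts on the spaces $M_k\supset S_k$ of modular and cusp forms of weight $k$ and all congruence levels. It preserves the volume-normalized Petersson product, which we denote $\lan\,,\ran$.

View $X$ as the space of positive $p$-planes, and orient these planes continuously. If $Q(x)>0$, the planes orthogonal to $x$ form a co-oriented submanifold $X_x$ of codimension $p$. The sum of the $X_x$ over an orbit of an arithmetic group in $G$ is a \emph{special cycle}, and it defines a class in $\ca H$. For $m>0$ and $\varphi\in\ca S(V)$, put $Z(m,\varphi)=\sum_{Q(x)=m}\varphi(x)X_x$.

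\begin{thm}[Kudla--Millson \cite{KM1,KM2}]\label{thm:KM}
Let $\Ga<G$ be a torsion-free arithmetic group and let $C\in H_p(\Ga;\C)$. For $\Ga$-invariant $\varphi$, the series
\[\theta_C(\varphi)=\varphi(0)\eu(C)+\sum_{m>0}\big(Z(m,\varphi)\cdot C\big)\,\ee(m\tau)\]
lies in $M_k$, and $\theta_C$ is $\Mp$-equivariant. Here $\eu$ is the suitably normalized Euler class, which is stable and vanishes for odd $p$. This holds in every signature. For orthogonal sums, $\theta_{C\times C'}(\varphi\otimes\varphi')=\theta_C(\varphi)\theta_{C'}(\varphi')$ up to a fixed sign.
\end{thm}

Define a linear map
\[\Theta:\ca S(V)\otimes\overline{S_k}\to\ca H,\qquad\Theta(\varphi\otimes\bar f)(C)=\lan\theta_C(\varphi),f\ran.\]
It is $\Mp$-invariant, and it is $\oO(V)$-equivariant up to an orientation character. When $p=q$, the same constructions for $-Q$ give maps $\theta^+_C$ and $\Theta^+$. When $p<q$ we set these equal to zero.

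If $\eu(C)=0$, then all translates of $\theta_C(\varphi)$ have zero constant term, so $\theta_C(\varphi)$ is a cusp form. On cusp forms of a fixed level, the $m$-th coefficient is a Petersson product. Hence $Z(m,\varphi)$ lies in the image of $\Theta$ modulo $\eu$. By the next lemma, so does every special cycle.

\begin{lem}\label{lem:orbit}
Let $\ca K\subset\tG(\A_f)$ be a compact open subgroup, and let $x\in V$ with $Q(x)>0$. The orbit of $x$ under $\tG(\Q)\cap\ca K$ is $V\cap\ca Kx$.
\end{lem}

\begin{proof}
Suppose $x'=\kappa x\in V$ with $\kappa\in\ca K$. The space $x^\perp$ is indefinite of dimension at least $4$, so its spinor norm is onto. By Witt's theorem, $x'=\gamma x$ with $\gamma\in\tG(\Q)$. Strong approximation for $\Spin(x^\perp)$ gives a rational $\delta\in\gamma^{-1}\kappa\ca K$ fixing $x$. Then $\gamma\delta\in\ca K$ and $\gamma\delta x=x'$.
\end{proof}

The case $r=1$ of \cite[Thm.~1.10]{BLMM} states that, for $n\ge5$ and $q\ge3$, the square-integrable harmonic classes of type $\pi^-$ for a congruence subgroup of $\SO(\Lam)$ are spanned by special cycles, modulo $\eu$. With Proposition \ref{prop:L2} and Lemmas \ref{lem:types} and \ref{lem:cong}, this gives the following.

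\begin{prop}\label{prop:special}
Assume $n\ge7$ and $(p,q)\ne(4,4)$. If $p\ge3$, or if $\Ga$ is a congruence subgroup of $\SO(\Lam)$, then $H^p(\Ga;\C)$ is spanned by stable classes and special cycles. When $p=q$ the special cycles for $-Q$ are included.
\end{prop}

\subsection{Products of modular forms.} The following is a Burger--Sarnak argument for a tensor product.

\begin{lem}\label{lem:mult}
Let $\theta\ne0$ be a square-integrable modular form of weight $j=k-2>0$, and let $f\in S_k$. If $\lan h\cdot g\theta,f\ran=0$ for all $h\in S_2$ and $g\in\Mp$, then $f=0$.
\end{lem}

\begin{proof}
Suppose not. Lift the forms to the adelic group and normalize $\|f\|=\|\theta\|=1$. Let $\mathsf R$ and $\mathsf L=\overline{\mathsf R}=-\mathsf R^*$ be the raising and lowering operators, with $-\mathsf{LR}$ the Laplacian in weight $0$. For holomorphic $F$ of weight $w$,
\[\mathsf L\mathsf R^iF=-i(w+i-1)\mathsf R^{i-1}F,\qquad\|\mathsf R^iF\|^2=i!\,(w)_i\|F\|^2,\]
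where $(w)_i=w(w+1)\cdots(w+i-1)$. Put
\[u_i=\mathsf R^if\cdot\overline{\mathsf R^ig\theta},\qquad w_i=\mathsf R^if\cdot\overline{\mathsf R^{i+1}g\theta},\qquad c_i=\frac1{i!\,(k)_i}.\]
The functions $u_i$ and $w_i$ are rapidly decreasing, of weights $2$ and $0$. With $w_{-1}=0$, the Leibniz rule gives
\[\mathsf Rw_i=u_{i+1}-(i+1)(j+i)u_i,\qquad\mathsf L(c_iu_i)=c_iw_i-c_{i-1}w_{i-1}.\]
By hypothesis $u_0\perp S_2$. Since $\mathsf Rw_i\perp S_2$, every $u_i$ is orthogonal to $S_2$. Fix an integer $T>16j(j+1)/3$, and put
\[v=\frac1T\sum_{r<T}\sum_{i\le r}c_iu_i,\qquad\text{so that}\qquad\mathsf Lv=\frac1T\sum_{r<T}c_rw_r.\]
Selberg's theorem \cite{Se} gives $\|\mathsf Lv\|^2\ge\frac3{16}\|v\|^2$.

Now let $g$ tend to infinity over $\SL_2(\Q_\ell)$ for a prime $\ell$. This group is mixing on $\SL_2(\Q)\bs\SL_2(\A)$, by strong approximation and \cite{HM}. So each inner product $\lan F_1\overline{gF_2},F_3\overline{gF_4}\ran$ among the functions above tends to $\lan F_1,F_3\ran\overline{\lan F_2,F_4\ran}$. In the limit the $u_i$ are orthogonal and $\|u_0\|=1$, so $\|v\|\ge1$. The $w_r$ also become orthogonal, with
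\[\|c_rw_r\|^2=\frac{(r+1)(j)_{r+1}}{(j+2)_r}=\frac{(r+1)j(j+1)}{j+r+1}\le j(j+1).\]
So in the limit $\|\mathsf Lv\|^2\le j(j+1)/T<3/16$, a contradiction.
\end{proof}

\subsection{Two families of flats.} Write $V=W\oplus W_0$ with $(W,Q)=(\Mat_2(\Q),\det)$. Write elements of $W$ as pairs of columns $(u,v)$. For $\varphi\in\ca S(W)$, define the partial Fourier transform
\[\hat\varphi(u,u')=\int_{\A_f^2}\varphi(u,v)\,\psi(\det(u',v))\,dv.\]
In this standard model, the Weil representation is right translation: $\widehat{g\varphi}(y)=\hat\varphi(yg)$. We use the operators
\[(n_z\varphi)(u,v)=\varphi(u,v+zu),\qquad(m_a\varphi)(u,v)=\varphi\big(au,\;av/\det a\big)\quad(a\in\GL_2),\]
which come from isometries of $W$. A change of variables gives
\begin{equation}\label{eqn:ops}
\widehat{n_z\varphi}(y)=\psi(z\det y)\hat\varphi(y),\qquad\widehat{m_a\varphi}(y)=|\det a|\,\hat\varphi(ay).
\end{equation}
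The first formula has the following consequence.
\begin{enumerate}
\item[($\dagger$)] Let $t\in\Q^\times$. A linear map $\lambda$ with $\lambda(n_z\varphi)=\psi(zt)\lambda(\varphi)$ for all $z\in\Q$ depends only on the restriction of $\hat\varphi$ to $\{\det y=t\}$.
\end{enumerate}
Indeed, if this restriction vanishes, then $\det y-t$ avoids some $M\hat\Z$ on the support of $\hat\varphi$. So the average of $\psi(-zt)n_z\varphi$ over $z\in M^{-1}\Z$ is zero.

\begin{lem}\label{lem:block}
Let $h\in S_2$, and let $\Ga'<\SL_2(\Z)$ be a torsion-free principal congruence subgroup fixing $h$. There is a combination $C$ of flat cycles of $\Ga'\times\Ga'$ such that $\theta^+_C=0$ and
\[\theta_C(\varphi)=\int_{\SL_2(\A_f)}\hat\varphi(g)\,g^{-1}h\,dg\]
for all $\Ga'$-bi-invariant $\varphi\in\ca S(W)$.
\end{lem}

\begin{proof}
The symmetric space of $W$ is $\HH\times\HH$. If $\det x>0$, then $X_x$ is the graph of the M\"obius map $x$, with its complex co-orientation up to a fixed sign. The special cycles for $-Q$ are graphs of antiholomorphic maps.

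Put $Y=\Ga'\bs\HH$. Given $h_1,h_2\in S_2(\Ga')$, choose $c_1,c_2\in H_1(Y;\C)$ whose images in the compactification $\bar Y$ are dual to $h_1dz$ and $\overline{h_2dz}$. Then $C=c_1\times c_2$ is a combination of flat cycles. Its intersection with a graph is, up to a fixed sign, the integral of $h_1dz_1\wedge\overline{h_2dz_2}$ over the graph. This vanishes on antiholomorphic graphs, so $\theta_C^+=0$. On holomorphic graphs it is a Petersson product with $h_2$. Choose $h_2$ to represent a suitable multiple of the functional $a_1$, the coefficient of $\ee(z)$. Then $\theta_C(\varphi)$ equals
\[\Psi_{h_1}(\varphi):=\frac1{[\SL_2(\Z):\Ga']}\sum_{x\in\Ga'\bs\GL_2^+(\Q)}\varphi(x)\,a_1(h_1|x)\,\ee(\tau\det x),\]
where $(h_1|x)\,dz=x^*(h_1dz)$.

This expression does not change when $\Ga'$ shrinks. So it defines a map $\Psi_{h_1}:\ca S(W)\to S_2$, which is equivariant by Theorem \ref{thm:KM}. The formula shows that $\Psi_{h_1}(n_z\varphi)=\psi(z)\Psi_{h_1}(\varphi)$, and that $\Psi_{h_1}$ is invariant under left translation by $\Ga'$. By ($\dagger$), it factors through a right-equivariant map $C_c^\infty(\SL_2(\A_f))\to S_2$ that is left invariant under the closure $\ca K'$ of $\Ga'$. Such a map is determined by its value on the indicator function of $\ca K'$. Hence
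\[\Psi_{h_1}(\varphi)=\int\hat\varphi(g)\,g^{-1}h_1'\,dg\qquad\text{for a unique }h_1'\in S_2(\Ga').\]

It remains to see that the linear map $h_1\mapsto h_1'$ is onto, or equivalently injective. If $h_1\ne0$, then $a_1(h_1|x)\ne0$ for some $x=\mathrm{diag}(1,r)$. Let $\varphi$ be the indicator function of a small neighborhood of $x$. Every rational matrix of determinant $r$ in this neighborhood lies in $\Ga'x$. So the $r$-th coefficient of $\Psi_{h_1}(\varphi)$ is nonzero.
\end{proof}

A periodic maximal flat for $W_0$ gives an equivariant map $\theta_0:\ca S(W_0)\to M_{k-2}$. To define it, take the theta series of a sufficiently deep quotient torus and divide by the volume of the torus. For $p=2$ the flat is a point.

\begin{lem}\label{lem:theta0}
The flat can be chosen so that the image of $\theta_0$ contains a nonzero square-integrable form.
\end{lem}

\begin{proof}
Suppose $p\ge3$, so that $q\ge4$. We have $W_0\cong\lan1\ran^{p-2}\oplus\lan-1\ran^{q-2}$. Using $\lan1,1\ran\cong\lan2,2\ran$ and $\lan1,1,1\ran\cong\lan2,3,6\ran$, write $W_0$ as the sum of a definite space and $p-2$ anisotropic planes of signature $(1,1)$. Take the product of their geodesics.

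For one plane, the theta series is Hecke's series $\sum\pm\varphi(x)\ee(Q(x)\tau)$. The sum runs over $x$ modulo units, and the sign records the component of $\{Q>0\}$ containing $x$. It is cuspidal because $\eu=0$. Let $\varphi$ be the indicator function of a small neighborhood of $x_0$. The terms with $Q(x)=Q(x_0)$ differ from $x_0$ by units congruent to $1$ to a large modulus. Such units are totally positive by Chevalley's theorem, so the series is nonzero. The product formula now gives a nonzero cusp form.

Suppose $p=2$, so that $W_0$ is definite. If $q=3$, use Jacobi's theta function, which is square-integrable. If $q\ge4$, choose $0\ne x_0\in W_0$ and $\kappa\in\SO(W_0)(\A_f)$ with $\kappa x_0\notin W_0$. Let $\varphi$ be the indicator function of a small neighborhood of $x_0$. Then $\theta_0(\varphi-\kappa\varphi)$ has a nonzero coefficient at $Q(x_0)$. It is cuspidal because $\kappa$ commutes with $\Mp$ and fixes $0$.
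\end{proof}

\subsection{Fourier--Jacobi coefficients.} The partial Fourier transform turns $\Phi\in\ca S(V)\otimes\overline{S_k}$ into a function $\hat\Phi$ on $\Mat_2(\A_f)$ with values in $\ca S(W_0)\otimes\overline{S_k}$. The action of $\Mp$ factors through $\SL_2(\A_f)$ and is given by $\widehat{g\Phi}(y)=g\hat\Phi(yg)$. For invertible $y$, define
\[J_y(\Phi)=\int_{\SL_2(\A_f)}g\hat\Phi(yg)\,dg,\qquad J=J_1.\]

\begin{prop}\label{prop:FJ}
If $\Theta(\Phi)+\Theta^+(\Phi^+)$ is null, then $J(\gamma\Phi)=0$ for all $\gamma\in\oO(V)$.
\end{prop}

\begin{proof}
The hypothesis passes to $\gamma\Phi$, so it suffices to show $J(\Phi)=0$. Let $h\in S_2$. Evaluate the null class on the product of the cycle from Lemma \ref{lem:block} and the torus from Lemma \ref{lem:theta0}, both taken at a sufficiently deep level. The term $\Theta^+(\Phi^+)$ contributes zero. Up to a fixed nonzero constant, a tensor $\varphi\otimes\varphi_0\otimes\bar f$ contributes
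\[\int\hat\varphi(g)\,\lan g^{-1}h\cdot\theta_0(\varphi_0),f\ran\,dg=\int\hat\varphi(g)\,\lan h\cdot\theta_0(g\varphi_0),gf\ran\,dg.\]
Write $J(\Phi)=\sum\varphi_i\otimes\bar f_i$ with the $\varphi_i\in\ca S(W_0)$ linearly independent. We conclude that
\begin{equation}\label{eqn:period}
\sum_i\lan h\cdot\theta_0(\varphi_i),f_i\ran=0.
\end{equation}

Use coordinates $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in W$ and $w\in W_0$. Each $\xi\in W_0$ gives two isometries of $V$:
\[(w,d)\mapsto\big(w+a\xi,\;d-(w,\xi)-aQ(\xi)\big),\qquad(w,b)\mapsto\big(w+c\xi,\;b+(w,\xi)+cQ(\xi)\big).\]
The value $\hat\Phi(1)$ is obtained by setting $a=1$, $c=0$ and integrating against $\psi(-b)\,db\,dd$. So these isometries act on $\hat\Phi(1)$ by translation by $\xi$ and by multiplication by $\psi((w,\xi))$. They commute with $\Mp$, so they act in the same way on $J(\Phi)=\int\widehat{g\Phi}(1)\,dg$.

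Therefore \eqref{eqn:period} remains true when we apply to the $\varphi_i$ any element of the algebra generated by translations and characters. On the functions on a finite abelian group, that algebra is the full matrix algebra. So we can send one $\varphi_i$ to an arbitrary $\varphi_0$ and the others to zero. Thus $\lan h\cdot\theta_0(\varphi_0),f_i\ran=0$ for all $h$ and $\varphi_0$. Lemmas \ref{lem:theta0} and \ref{lem:mult} give $f_i=0$.
\end{proof}

\begin{cor}\label{cor:lift}
If $\Theta(\Phi)+\Theta^+(\Phi^+)$ is null, then both summands are stable.
\end{cor}

\begin{proof}
By symmetry it suffices to treat $\Theta(\Phi)$. Its harmonic representative $\omega$ is periodic under the real one-parameter group $n_z$. Expand $n_z\omega=\sum_{t\in\Q}\ee(-zt)\,\omega_t$.

Fix $t\ne0$ and $y\in\GL_2(\Q)$ of determinant $t$. By the uniqueness in Proposition \ref{prop:L2}, $\Phi\mapsto\omega_t$ is a well-defined linear map on all of $\ca S(V)\otimes\overline{S_k}$. By ($\dagger$) it depends only on the restriction of $\hat\Phi$ to $y\SL_2(\A_f)$. It is also $\SL_2(\A_f)$-invariant, so it factors through $J_y$ by the uniqueness of Haar measure.

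For our $\Phi$, Proposition \ref{prop:FJ} and \eqref{eqn:ops} give $J_y(\Phi)=0$. Hence $\omega$ is invariant under all real $n_z$. The same holds for all rational conjugates of this group. These generate a dense subgroup of $G$, so $\omega$ is $G$-invariant.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:span}]
For $p=q\ge5$, combine Proposition \ref{prop:special} and Corollary \ref{cor:lift}.

For $(p,q)=(2,3)$, the quotient $\Ga\bs X$ is a Siegel threefold. Decompose the harmonic representative of a null class as $\omega^{2,0}+\omega^{1,1}+\omega^{0,2}$. Hoffman--He \cite{HH} proved that $H^{1,1}$ is spanned by Humbert surfaces, which are the special cycles. The forms $\omega^{2,0}$ and $\overline{\omega^{0,2}}$ are holomorphic, and they extend to any smooth compactification \cite{FP}.

Restrict to a product $Y\times Y$ of modular curves covered by a rational translate of $\HH\times\HH$. The three classes restrict to elements of $H^1(\bar Y)\otimes H^1(\bar Y)\subset H^2(Y\times Y)$ of Hodge types $(2,0)$, $(1,1)$, and $(0,2)$. Their sum vanishes on flat cycles, so each is zero. Thus $\omega^{2,0}$ and $\omega^{0,2}$ vanish on all rational translates of $\HH\times\HH$, hence on all real translates. They are therefore zero, as in the proof of Proposition \ref{prop:local}. Corollary \ref{cor:lift} shows that $\omega^{1,1}$ is stable.
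\end{proof}

\section{Counting flat cycles and an application to manifold bundles}\label{sec:count}

Assume $p\ge2$ and $n\ge7$. Then $\Lam=U\oplus U\oplus\Lam_0$, where $U$ is the hyperbolic plane, and $U\oplus U\cong(\Mat_2(\Z),\det)$.

\subsection{The lower bound in Theorem \ref{thm:growth}.} It suffices to find a large space of $\Ga(N)$-invariant tensors $\Phi$ on which $\Theta(\Phi)$ is null only for $\Phi=0$.

{\bf The space.} Take $Q(x)=-x\cdot x/2N$. Identify $U\oplus U$ with the lattice of $(u,v/N)\in W$ with $u,v\in\Z^2$. Let $D\subset\ca S(W)$ be the space of functions on this lattice modulo $N$. The partial Fourier transform identifies $D$ with $\C[\Mat_2(\Z/N)]$. So $D$ is stable under the Weil action of $\SL_2(\hat\Z)$, and $D=\bigotimes_{\ell\mid N}D_\ell$.

Let $D_0\subset\ca S(W_0)$ be the span of the translates of the functions on $\Lam_0/N\Lam_0$ under the preimage of $\SL_2(\hat\Z)$ in $\Mp$. Then $\dim D_0\ge N^{n-4}$, and $\Ga(N)$ acts trivially on $D\otimes D_0$.

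The group $B=\SL_2(\Z)$ acts on $\Mat_2(\Z)=U\oplus U$ by right multiplication. This action is by isometries, so it commutes with the Weil action. Let $E_\ell\subset D_\ell$ consist of the $\varphi$ with $\hat\varphi$ supported on invertible matrices, and let $E_\ell'$ be its span under $B$. Since $N\ge3$, some prime power $M=\ell_0^{j_0}\ge3$ divides $N$ exactly. Put
\[E'=\bigotimes_{\ell\ne\ell_0}E_\ell',\qquad\ca E=\big(E_{\ell_0}\otimes E'\otimes D_0\otimes\overline{S_k}\big)^{\SL_2(\hat\Z)}.\]

{\bf Injectivity.} Let $\Phi\in\ca E$ with $\Theta(\Phi)$ null. By Proposition \ref{prop:FJ} and strong approximation, $J(g\Phi)=0$ for all $g\in\tG(\A_f)$. Let $a\in\prod_{\ell\mid N}\GL_2(\Z_\ell)$. Since $\dim W_0\ge3$, the local spinor norms of $W_0$ are onto. So $m_as$ lifts to $\tG(\A_f)$ for some $s\in\SO(W_0)(\A_f)$. By \eqref{eqn:ops}, $J_a(b\Phi)=0$ for all $b\in B$.

Since $b\Phi$ is $\SL_2(\hat\Z)$-invariant and its transform is supported on $\Mat_2(\hat\Z)$, the vector $J_a(b\Phi)$ is a positive multiple of $\widehat{b\Phi}(a)$. So $\Phi$ is orthogonal, in the factor $D$, to all $B$-translates of $\bigotimes E_\ell$. These span $\bigotimes E_\ell'$, which contains $E_{\ell_0}\otimes E'$. Hence $\Phi=0$.

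{\bf Dimension.} Let $\ell^j$ divide $N$ exactly. By \eqref{eqn:ops}, the element $\left(\begin{smallmatrix}1&N/\ell\\0&1\end{smallmatrix}\right)\in B$ multiplies $\hat\varphi(y)$ by $\psi(\det y/\ell)$, so its fixed space is $E_\ell^\perp$. Thus $(E_\ell')^\perp$ is the fixed space of its normal closure in $\SL_2(\Z/\ell^j)$. This group has at least $\ell^2$ elements. It permutes $\Mat_2(\Z/\ell^j)$, and each nontrivial element fixes a proportion at most $\ell^{-2}$ of the matrices. Burnside's lemma gives
\[\dim E_\ell'\ge(1-\ell^{-2})^2\,\ell^{4j}.\]

Next, $E_{\ell_0}=\C[\GL_2(\Z/M)]$ is a sum of $|(\Z/M)^\times|$ regular representations of $\SL_2(\Z/M)$. Each contributes to $\ca E$ a space of weight $k$ cusp forms on the modular curve of full level $M$, with values in a unitary representation of dimension $r=\dim E'\dim D_0$.

Put $\mu=\frac12|\SL_2(\Z/M)|$. The curve has $\mu/M$ cusps and genus $1+\mu/12-\mu/2M$. The cusp forms are the sections of a bundle of rank $r$, whose degree is at least $r(k\mu/12-\mu/M)$ by the valence formula. Since $k\ge7/2$ and $M\ge3$, Riemann--Roch gives at least
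\[r\mu\Big(\frac{k-1}{12}-\frac1{2M}\Big)\ge\frac{r\mu}{24}\]
independent sections. Using $|\GL_2(\Z/M)|\ge\frac38M^4$, we conclude that
\[\dim\ca E\ge\frac{r\,|\GL_2(\Z/M)|}{48}\ge\frac{N^n}{128\,\zeta(2)^2}>\frac{N^n}{350}.\]

\subsection{The upper bound in Theorem \ref{thm:growth}.} Take $Q(x)=-x\cdot x/2$. Let $L=\Lam$ if $\Lam$ is even, and $L=U\oplus U\oplus2\Lam_0$ otherwise. Let $\ca K_N\subset\tG(\A_f)$ be the subgroup that preserves $L$ and acts trivially on $L^*/NL$. Put $\Ga_N=\tG(\Q)\cap\ca K_N$.

\begin{lem}\label{lem:eichler}
Let $x,x'\in L^*$ be primitive, with $Q(x)=Q(x')>0$ and $x\equiv x'$ modulo $NL$. Then $x'\in\Ga_Nx$.
\end{lem}

\begin{proof}
For $N=1$ this is Eichler's criterion \cite[Prop.~3.3]{GHS}. Write $L=U\oplus L_1$, and let $e\in U$ be a primitive isotropic vector. Since $\Ga_1$ normalizes $\Ga_N$, the case $N=1$ allows us to assume $(x,e)=1$. By Lemma \ref{lem:orbit} and the case $N=1$, it suffices to move $x'$ to $x$ over $\Z_\ell$ for each $\ell\mid N$.

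The number $u=(x',e)$ is a unit congruent to $1$ modulo $N$. Acting by $\mathrm{diag}(u,u^{-1})$ on both copies of $U$, we may assume $(x',e)=1$. The $L_1^*$-components of $x$ and $x'$ differ by some $\xi\in NL_1\otimes\Z_\ell$, and the Eichler transvection attached to $e$ and $\xi$ makes them equal. The two vectors then coincide, because they have the same norm. Both isometries have trivial spinor norm and lift to $\ca K_N$.
\end{proof}

By Lemma \ref{lem:eichler} and M\"obius inversion, every special cycle for $\Ga_N$ is a combination of the classes $Z(m,1_{\nu+NL})$ with $\nu\in L^*/NL$. Apply Theorem \ref{thm:KM} to the form $Q/N$, for which $NL$ is an even lattice with dual $L^*$. It shows that these classes are the coefficients of a modular form for $\Mp_2(\Z)$ with values in $\C[L^*/NL]$. By the valence formula, they span a space of dimension at most $(1+k/12)\,|L^*/L|\,N^n$. The same holds for $-Q$ when $p=q$. Finally, $\Ga_{cN}$ maps into $\Ga(N)$ for a constant $c$ depending only on $\Lam$. The bound now follows from Proposition \ref{prop:special}. This completes the proof of Theorem \ref{thm:growth}.

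\subsection{Level one.}
\begin{proof}[Proof of Theorem \ref{thm:one}]
Here $L=L^*=\Lam$. By the preceding argument with $N=1$, the space $H^p(\Ga(1);\C)$ is spanned by stable classes and the classes $\Theta(1_\Lam\otimes\bar f)$ and $\Theta^+(1_\Lam\otimes\bar f)$ with $f\in S_k(\SL_2(\Z))$. The vector $J(1_\Lam\otimes\bar f)$ is a positive multiple of $1_{\Lam_0}\otimes\bar f$. By Proposition \ref{prop:FJ}, if $\Theta(1_\Lam\otimes\bar f)+\Theta^+(1_\Lam\otimes\bar f')$ is null, then $f=0$. When $p=q$, also $f'=0$ by symmetry. So the quotient of $H^p(\Ga(1);\C)$ by the null classes has the stated dimension. This quotient is dual to the span of the flat cycles.
\end{proof}

\subsection{Manifold bundles.}
\begin{proof}[Proof of Corollary \ref{cor:diff}]
For even $d\ge4$ and $g\ge4$, Krannich \cite[Appendix]{Tsh} proved that $H^i(\Ga;\Q)\to H^i(B\Diff^\Ga(W_g);\Q)$ is injective for finite-index $\Ga$ and $i\le d+\min(d-4,g-1)$. This range contains $i=g$. Now apply Theorem \ref{thm:growth} with $p=q=g$.
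\end{proof}

\end{document}
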